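\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\va}{\varepsilon}
\newcommand{\lda}{\lambda}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
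\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Weyl's Law in Periodic Homogenization]{Weyl's Law and Sharp Rates for Dirichlet Eigenvalues in Periodic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet eigenvalues $\lda_{\va,k}$ of $-\dv(A(x/\va)\nabla)$ in a bounded $C^{1,1}$ domain of $\R^n$, where $A$ is symmetric, periodic and only measurable. We prove Weyl's law with the sharp remainder $O(\lda^{(n-1)/2})$, uniformly in $\va$, from the homogenization regime up to wavelengths comparable to the period. The main term is given by the Bloch bands, and only a discrete set of values of $\va^2\lda$ has to be avoided. If almost every normal is irrational, we identify the surface term on all windows of $\va^2\lda$ that are long compared with $\va$. We also prove that $|\lda_{\va,k}-\lda_{0,k}|\leq C(\va\lda_{0,k}+\va^2\lda_{0,k}^2)$. This bound is optimal in both $\va$ and $k$, and it improves the bound $C\va\lda_{0,k}^{3/2}$ of Kenig, Lin and Shen.
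\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}

Let $n\geq2$ and let $\om\subset\R^n$ be a bounded domain. This paper concerns the Dirichlet spectrum of the scalar operators
\[
\cL_\va=-\dv\left[A\left(\frac{x}{\va}\right)\nabla\right],\quad\va\in(0,1].
\]
The following conditions on the real measurable matrix $A$ are in force throughout.
\begin{itemize}
\item Symmetry: $A(y)=A(y)^T$.
\item Ellipticity: $\mu|\xi|^2\leq A(y)\xi\cdot\xi\leq\mu^{-1}|\xi|^2$ for all $y,\xi\in\R^n$, with $\mu\in(0,1]$.
\item Periodicity: $A(y+z)=A(y)$ for all $z\in\Z^n$.
\end{itemize}
Let $\chi_j\in H^1(\T^n)$ be the solution of $\dv(A(e_j+\nabla\chi_j))=0$ with mean zero. The homogenized operator is $\cL_0=-\dv(\widehat A\nabla)$, where $\widehat Ae_j=\int_{\T^n}A(e_j+\nabla\chi_j)$. For $\va\in[0,1]$ we denote the Dirichlet eigenvalues of $\cL_\va$ in $\om$ by $\lda_{\va,1}\leq\lda_{\va,2}\leq\cdots$, and we set
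\[
N_\va(\lda)=\#\{k:\lda_{\va,k}\leq\lda\}.
\]

Our starting point is a recent theorem of Wang \cite{Wan26}. For H\"older continuous $A$ and a $C^{1,1}$ domain, it bounds the difference of the Dirichlet heat kernels of $\cL_\va$ and $\cL_0$ by $C\va t^{-(n+1)/2}e^{-\kappa|x-y|^2/t}$. Its counterpart for eigenvalues is the estimate of Kenig--Lin--Shen \cite{KLS13},
\begin{equation}\label{KLS}
|\lda_{\va,k}-\lda_{0,k}|\leq C\va\lda_{0,k}^{3/2}.
\end{equation}
Both results also cover systems. In both, the relative error is the period divided by the length scale, which is $t^{1/2}$ or $\lda^{-1/2}$. This leaves two questions. Is this the true error for the spectrum? What replaces $\cL_0$ when the wavelength approaches the period, where both estimates become void?

For fixed $k$, first-order corrections were found by Santosa--Vogelius \cite{SV93}, Moskow--Vogelius \cite{MV97} and Zhuge \cite{Zhu20}. In one dimension, Castro--Zuazua \cite{CZ00a,CZ00b} analyzed low and high frequencies in detail. In higher dimensions, Allaire--Conca \cite{AC98} showed that the limit points of $\va^2\lda_{\va,k}$ come from Bloch waves and from boundary layers. We count the eigenvalues throughout this range, with the precision known for the Laplacian.

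For $\theta\in\R^n$, let $\omega_1(\theta)^2\leq\omega_2(\theta)^2\leq\cdots$, with $\omega_j\geq0$, be the eigenvalues of $-(\nabla+\ii\theta)\cdot A(\nabla+\ii\theta)$ on $\T^n$; see \cite{Kuc16}. With $Y^*=[-\pi,\pi]^n$, the integrated density of states is
\[
\cN(E)=(2\pi)^{-n}\sum_j\left|\{\theta\in Y^*:\omega_j(\theta)^2\leq E\}\right|.
\]
Our main result is the following.

\begin{thm}\label{thm-weyl}
There is a set $\cT\subset(0,\infty)$, depending only on $A$ and with finitely many points in each bounded interval, that has the following property. Let $\om$ be a bounded $C^{1,1}$ domain and let $J\subset[0,\infty)\setminus\cT$ be compact. Then
\begin{equation}\label{weyl}
\left|N_\va(\lda)-\va^{-n}|\om|\,\cN(\va^2\lda)\right|\leq C\lda^{\frac{n-1}{2}}
\end{equation}
for all $\va\in(0,1]$ and $\lda\geq1$ with $\va^2\lda\in J$. The constant $C$ depends only on $A$, $\om$ and $J$.
\end{thm}

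\begin{rem}
We compare Theorem \ref{thm-weyl} with earlier work.
\begin{enumerate}
\item One may take $J=[0,E_0]$ with $E_0$ small, so \eqref{weyl} holds for all $1\leq\lda\leq E_0\va^{-2}$. Higher bands are covered too, with no hypothesis on their crossings or on the shape of their level sets.
\item For $A=I$ and smooth $\om$, \eqref{weyl} is the theorem of Seeley \cite{See78,See80} and Pham The Lai \cite{Pha81}. The order of the remainder is already optimal in that case.
\item The convergence of $\va^nN_\va(\va^{-2}E)$ to $|\om|\cN(E)$ at continuity points of $\cN$ is classical \cite{Shu79}. For Schr\"odinger operators, the effect of the boundary is known to be of surface order after smoothing in $E$ \cite{Nak01}, and in expectation for random potentials in the localized regime \cite{DGHKM18}. At a fixed energy, even a local perturbation can move arbitrarily many eigenvalues across $E$ \cite{Kir87}. To our knowledge, \eqref{weyl} is new also for smooth $A$ and a fixed value of $\va^2\lda$.
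\end{enumerate}
\end{rem}

The next theorem identifies the second term. We write $\nu$ for the outer unit normal.

\begin{thm}\label{thm-surface}
Let $\om$ be a bounded $C^{1,1}$ domain such that $\{x\in\pa\om:\nu(x)\in\R\Z^n\}$ has surface measure zero. Then for all $E>0$ outside a countable set there is a number $\cS(E)$ such that
\[
\frac1\rho\int_E^{E+\rho}\left(N_\va(\va^{-2}E')-\va^{-n}|\om|\,\cN(E')\right)\ud E'=\va^{1-n}\left(\cS(E)+o(1)\right)
\]
whenever $\rho\to0$ and $\va/\rho\to0$. The number $\cS(E)$ is given by the half-space formula \eqref{surface}.
\end{thm}

Our last theorem answers the first question above.

\begin{thm}\label{thm-rate}
Let $\om$ be a bounded domain that is $C^{1,1}$ or convex. Then for all $\va\in(0,1]$ and $k\geq1$,
\begin{equation}\label{rate}
|\lda_{\va,k}-\lda_{0,k}|\leq C\left(\va\lda_{0,k}+\va^2\lda_{0,k}^2\right),
\end{equation}
where $C$ depends only on $\mu$ and $\om$. For $\om=(0,1)^n$ there are a smooth $A$, a constant $c>0$ and a sequence $\va\to0$ along which $\lda_{0,k}-\lda_{\va,k}\geq c(\va\lda_{0,k}+\va^2\lda_{0,k}^2)$ for every $k$ with $\va^2\lda_{0,k}\leq c$.
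\end{thm}

Near the origin, $\omega_1^2$ is even and analytic, and
\begin{equation}\label{burnett}
\omega_1(\theta)^2=\widehat A\theta\cdot\theta-q(\theta)+O(|\theta|^6),
\end{equation}
where the quartic form $q$ is nonnegative \cite{COV06}. Let $\beta$ be the mean of $q(\widehat A^{-1/2}\,\cdot\,)$ over the unit sphere.

\begin{cor}\label{cor}
Let $\om$ be a bounded $C^{1,1}$ domain. Uniformly in $\va\in(0,1]$, $k\geq1$ and $t>0$,
\begin{gather}
\lda_{\va,k}=\lda_{0,k}-\beta\va^2\lda_{0,k}^2+O\left(\lda_{0,k}^{1/2}+\va^4\lda_{0,k}^3\right),\label{cor1}\\
\left|\tr e^{-t\cL_\va}-\tr e^{-t\cL_0}\right|\leq C\left(\va+\va^2t^{-1}\right)t^{-\frac n2}.\label{cor2}
\end{gather}
\end{cor}

\begin{rem}
We add three comments on the scope of these results.
\begin{enumerate}
\item Integrating the kernel estimate of \cite{Wan26} gives the factor $\va t^{-1/2}$ in place of $\va+\va^2t^{-1}$. So for $\va^2\ll t\ll1$ the heat trace converges faster than that estimate predicts.
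\item Suppose that $N_0$ has a two-term Weyl expansion, as in Ivrii's theorem \cite{Ivr80}. By \eqref{rate}, $N_\va$ has the same expansion when $\lda\to\infty$ and $\va^{4/3}\lda\to0$. If $\beta>0$, then by \eqref{cor1} this is false for $\va^{-4/3}\ll\lda\ll\va^{-2}$. The two terms of \eqref{rate} balance at $\lda=\va^{-1}$. The exponents $1$ and $4/3$ also occur in recent work on the observability of waves \cite{GWW26,HZ26}.
\item We prove nothing at the energies in $\cT$, and we do not treat systems. Nor do we remove the average in Theorem \ref{thm-surface}. On windows of length $O(\va)$, closed billiard trajectories enter the problem even when $A=I$; see \cite{Ivr16}.
\end{enumerate}
\end{rem}

\subsection{Strategy of the proofs}

Rescale so that the wavelength is one and the domain has size $R=\lda^{1/2}$. At distance $r$ from the boundary, waves do not feel the boundary before a time of order $r$. A Tauberian argument then bounds the error in the local number of states by $C/r$ per unit volume. Each dyadic layer contributes $R^{n-1}$, and the sum loses a logarithm.

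For smooth coefficients the logarithm is removed by following waves for a longer time \cite{See78}. We use the form of this idea that is due to Ivrii, in which a wave packet is followed only in the time direction that takes it away from the boundary; see \cite{Ivr16}. This form is what our problem needs. At the scale of the wavelength, the boundary cuts a measurable medium in an arbitrary position, so no description of the reflected wave is available.

We apply the idea to packets of Bloch waves. They move with the group velocity for a time $r^{9/8}$, even for measurable $A$, unless two bands nearly cross. Near crossings we use only the time $r$. Resolution of singularities shows that crossings carry a fraction $O(r^{-\gamma})$ of the states in every energy window, however short. The use of subanalytic geometry to confine the exceptional energies to a discrete set goes back to G\'erard--Nier \cite{GN98}.

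For Theorem \ref{thm-rate} we estimate the quadratic form of $\cL_\va^{-1}-\cL_0^{-1}$ instead of its norm. For band-limited trial functions, the interior term of order $\va$ in the energy vanishes exactly. A boundary term remains, and Rellich's identity controls it.

\subsection{Organization of the paper}

Section \ref{sec-pre} contains the tools. Theorems \ref{thm-weyl} and \ref{thm-surface} are proved in Section \ref{sec-weyl}, and Theorem \ref{thm-rate} and Corollary \ref{cor} in Section \ref{sec-rate}. The lemma on band crossings is proved in Appendix \ref{app}.

\subsection{Notation and conventions}

\begin{itemize}
\item The letters $C,c$ stand for positive constants that may vary between occurrences. A quantity is $O(r^{-\infty})$ if it is at most $C_Nr^{-N}$ for every $N$.
\item For operators, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. For functions, $\|\cdot\|$ is the $L^2$ norm.
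\item Cubes have sides parallel to the axes, and $3Q$ is the cube concentric with $Q$ with three times its side. Surface measure is written $\mathrm{d}S$, and $F^\va(x)=F(x/\va)$.
\end{itemize}

\section{Preliminaries}\label{sec-pre}

\subsection{Bloch bands}

The functions $\omega_j$ are $2\pi\Z^n$-periodic. By the min--max principle they are Lipschitz with constant $\mu^{-1/2}$, they tend to infinity uniformly as $j\to\infty$, and
\begin{equation}\label{lower}
\omega_1(\theta)\geq\mu^{1/2}|\theta|,\quad\omega_2(\theta)\geq\mu^{1/2}\pi\quad\text{for }\theta\in Y^*.
\end{equation}
We measure how close the $j$-th band is to a crossing by
\[
\delta_j(\theta)=\inf\left\{|\theta-\theta'|+|\omega_i(\theta')-\omega_j(\theta')|:\ \theta'\in\R^n,\ i\geq1,\ \omega_i(\theta')\neq\omega_j(\theta')\right\}.
\]

\begin{lem}\label{lem-bands}
There is a set $\cT\subset(0,\infty)$, with finitely many points in each bounded interval, such that the following holds. For every compact $J\subset[0,\infty)\setminus\cT$ there are $C,\alpha,\tau_0>0$ with
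\[
\sum_j\left|\{\theta\in Y^*:|\omega_j(\theta)-h|\leq\tau h,\ \delta_j(\theta)\leq wh\}\right|\leq Ch^n\tau\min(w,1)^\alpha
\]
whenever $h>0$, $h^2\in J$, $0<\tau\leq\tau_0$ and $0<w\leq\infty$.
\end{lem}

The proof is in Appendix \ref{app}. This $\cT$ is the set in Theorem \ref{thm-weyl}.

For $h>0$, let $L=-\dv(A(x/h)\nabla)$ on $\R^n$ and $B=L^{1/2}$. The Floquet transform decomposes $L$ over the torus $\T_h^*=\R^n/2\pi h^{-1}\Z^n$ into the operators
\[
L(\xi)=-(\nabla+\ii\xi)\cdot A(x/h)(\nabla+\ii\xi)\quad\text{on }\R^n/h\Z^n.
\]
Their eigenvalues are $b_j(\xi)^2$, where $b_j(\xi)=h^{-1}\omega_j(h\xi)$. Multiplication by $x$ becomes $\ii\nabla_\xi$. We identify a function on $\T_h^*$ with the Fourier multiplier that it defines; this multiplier is scalar on each fibre and commutes with $B$. If $M\geq0$ has fibres $M(\xi)$ and $Y$ is a period cell, then
\begin{equation}\label{trace}
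\tr(\one_YM\one_Y)=(2\pi)^{-n}|Y|\int_{\T_h^*}\tr M(\xi)\ud\xi.
\end{equation}

\begin{lem}\label{lem-move}
Let $M$ have smooth fibres $M(\xi)$, compactly supported in a ball of radius less than $\pi/h$. Let $y\in\R^n$, $N\geq1$, and let $Q$ be a cube of side $r$. Then
\[
\|\one_{\R^n\setminus(3Q+y)}M\one_Q\|\leq2n\,r^{-N}\max_i\sup_\xi\left\|\pa_{\xi_i}^N\left(e^{\ii y\cdot\xi}M(\xi)\right)\right\|.
\]
\end{lem}

\begin{proof}
Fix $i$, and put $M_0=M$ and $M_{l+1}=(x_i-y_i)M_l-M_lx_i$. The fibres of $M_l$ are $e^{-\ii y\cdot\xi}(\ii\pa_{\xi_i})^l(e^{\ii y\cdot\xi}M(\xi))$. Let $p=\sup_Qx_i$ and $Z_l=\one_{\{x_i-y_i\geq p+r\}}M_l\one_Q$. Then
\[
Z_l=\int_0^\infty e^{-s(x_i-y_i-p)}Z_{l+1}e^{s(x_i-p)}\ud s,
\]
so $\|Z_l\|\leq r^{-1}\|Z_{l+1}\|$. The opposite half-space is treated in the same way, and these $2n$ half-spaces cover the complement of $3Q+y$.
\end{proof}

\subsection{Spectral functions}

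For an open set $D\subset\R^n$, let $L_D$ be the Dirichlet realization of $L$ and $B_D=L_D^{1/2}$. Functions of $B_D$ are extended by zero to $L^2(\R^n)$. The heat kernel satisfies Aronson's bound \cite{Aro68}
\begin{equation}\label{aronson}
0\leq G_D(t;x,y)\leq Ct^{-n/2}e^{-c|x-y|^2/t},
\end{equation}
with constants that depend only on $n$ and $\mu$. The projection $\one_{[0,E]}(L_D)$ has a continuous kernel in $D\times D$, whose diagonal we denote by $e_D(E;y)$. It is nondecreasing in $E$, its Laplace--Stieltjes transform is $G_D(t;y,y)$, and $0\leq e_D(E;y)\leq CE^{n/2}$. We omit the subscript when $D=\R^n$.

\begin{lem}\label{lem-speed}
Let $O$ be a measurable subset of a cube of side $\ell\geq1$. Let $F$ be an even Borel function supported in $[-s_0,s_0]$, with $|F|\leq1$. Then
\begin{equation}\label{traceclass}
\|F(B_D)\one_O\|_1\leq C\ell^n.
\end{equation}
Suppose also that $F$ is smooth and $\dist(O,\R^n\setminus D)\geq r\geq1$. Put $I=\int_{|t|\geq\mu^{1/2}r}|\widehat F(t)|\ud t$. Then
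\begin{align}
\|(F(B_D)-F(B))\one_O\|&\leq I,\label{speed}\\
\|\one_O(F(B_D)-F(B))\one_O\|_1&\leq C\ell^n\left(I+O(r^{-\infty})\right).\label{speedtrace}
\end{align}
The constants depend only on $n$, $\mu$ and $s_0$.
\end{lem}

\begin{proof}
Let $Q$ be a unit cube with centre $x_0$, and let $W=(1+|x-x_0|)^n$. By \eqref{aronson}, the operators $e^{-L_D}W^{-1}$ and $We^{-L_D}\one_Q$ have bounded Hilbert--Schmidt norms. Hence $\|e^{-2L_D}\one_Q\|_1\leq C$. Summing over unit cubes gives \eqref{traceclass}.

Waves travel with speed at most $\mu^{-1/2}$, so $\cos(tB_D)\one_O=\cos(tB)\one_O$ for $|t|<\mu^{1/2}r$. Now \eqref{speed} follows from $F(s)=(2\pi)^{-1}\int\widehat F(t)\cos(ts)\ud t$.

Finally, write $F=F_1F$ with a fixed even cutoff $F_1$. Apply the inequality
\begin{equation}\label{product}
\|Y^*Z-Y_0^*Z_0\|_1\leq\|Y\|_1\|Z-Z_0\|+\|Y-Y_0\|\|Z_0\|_1
\end{equation}
to $Y=F_1(B_D)\one_O$, $Z=F(B_D)\one_O$ and their analogues $Y_0,Z_0$ for $B$. This gives \eqref{speedtrace}.
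\end{proof}

We also need a standard Tauberian lemma.

\begin{lem}\label{lem-tauber}
Let $m,m'$ be finite positive measures on $[0,\infty)$, and let $T\geq1$. If $|\widehat m-\widehat m'|\leq\kappa$ on $[0,T]$ or on $[-T,0]$, then
\[
|m'([0,1])-m([0,1])|\leq C\int(1+T|s-1|)^{-2}\ud m(s)+CT\kappa.
\]
\end{lem}

\begin{proof}
Since the measures are real, the hypothesis holds on all of $[-T,T]$. Selberg's functions $F_-\leq\one_{[-1,1]}\leq F_+$, see \cite{Vaa85}, have Fourier transforms supported in $[-T,T]$ and bounded by an absolute constant. They satisfy $F_+(s)-F_-(s)\leq C(1+T||s|-1|)^{-2}$. We have $|\int F_\pm\ud(m'-m)|\leq CT\kappa$, and the claim follows.
\end{proof}

\section{Weyl's Law}\label{sec-weyl}

Fix $J$ and $\om$ as in Theorem \ref{thm-weyl}. Let $h>0$ with $h^2\in J$, let $R\geq1$, and set
\[
D=R\om,\quad d(x)=\dist(x,\R^n\setminus D).
\]
Constants may depend on $A$, $\om$ and $J$, but not on $h$ or $R$.

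\subsection{A local estimate}

\begin{lem}\label{lem-geometry}
Let $x_0\in D$ and $v\in\R^n$. For one of the two signs, $d(x_0\pm tv)\geq d(x_0)/2$ whenever $t\geq0$ and $t|v|\leq c(R\,d(x_0))^{1/2}$.
\end{lem}

\begin{proof}
The domain $D$ satisfies the interior ball condition with a radius $R_1=c_1R$. Put $d_0=d(x_0)$. The claim is clear if $d_0\geq R_1$. Otherwise $D$ contains a ball of radius $R_1$ whose centre $z$ satisfies $|x_0-z|=R_1-d_0$. Choose the sign so that $\pm v\cdot(x_0-z)\leq0$. If $t^2|v|^2\leq R_1d_0/4$, then
\[
|x_0\pm tv-z|^2\leq(R_1-d_0)^2+t^2|v|^2\leq(R_1-d_0/2)^2.\qedhere
\]
\end{proof}

The following estimate is the core of the paper. Finite speed of propagation alone would give the bound $Cr^{n-1}$.

\begin{prop}\label{prop-local}
There are $r_0,\gamma>0$ with the following property. Let $Q$ be a cube with side $r\geq r_0$ and centre $x_0$, where $d(x_0)\geq10\sqrt n\,r$. Let $\eta\in C_0^\infty(Q)$ be real, with $|\nabla^N\eta|\leq C_Nr^{-N}$ for all $N\geq0$. Then
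\[
\left|\int\eta(y)^2\left(e_D(1;y)-e(1;y)\right)\ud y\right|\leq Cr^{n-1}\left(r^{-\gamma}+(r/R)^{1/2}\right).
\]
\end{prop}

\begin{proof}
Put $w=r^{-1/4}$ and $\sigma=r^{-1/2}$. We take $r_0$ large, so that $w$ and $\sigma/w$ are small.

\emph{Step 1: localization in energy and quasimomentum.} Let $\zeta$ be an even smooth function with $0\leq\zeta\leq1$ and $|\zeta^{(N)}|\leq C_Nw^{-N}$. We require that it be supported in $\{||s|-1|\leq w\}$ and equal to one on $\{||s|-1|\leq w/2\}$. The function $(1-\zeta^2)\one_{[-1,1]}$ is smooth at scale $w$. By \eqref{speedtrace}, its contribution to the integral in the statement is $O(r^{-\infty})$.

By \eqref{lower}, the set $\{b_1\leq2\}\subset\T_h^*$ lies in a ball of bounded radius. Partition its unit neighbourhood into $O(\sigma^{-n})$ measurable sets $\Theta_a$, $a\geq1$, each within distance $\sigma$ of a point $\xi_a$. We do this so that the balls $\cU_a$ with centres $\xi_a$ and radius $3\sigma$ have bounded overlap. Let $\Theta_0$ be the rest of $\T_h^*$. For $a\geq0$ define
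\[
X_a=\eta\one_{\Theta_a},\quad Z_a^D(t)=e^{-\ii tB_D}\zeta(B_D)X_a,\quad m_a^D(S)=\tr\left(X_a^*(\zeta^2\one_S)(B_D)X_a\right),
\]
where $\one_{\Theta_a}$ acts as a Fourier multiplier. Define $Z_a$ and $m_a$ in the same way with $B$ in place of $B_D$. Since $\sum_aX_aX_a^*=\eta^2$, it remains to estimate
\begin{equation}\label{goal}
\sum_{a\geq0}\left|m_a^D([0,1])-m_a([0,1])\right|.
\end{equation}
We have $\widehat m_a^D(t)=\tr(Z_a^D(0)^*Z_a^D(t))$. Thus \eqref{traceclass} and \eqref{product} give
\begin{equation}\label{fourier}
|\widehat m_a^D(t)-\widehat m_a(t)|\leq Cr^n\left(\|Z_a^D(0)-Z_a(0)\|+\|Z_a^D(t)-Z_a(t)\|\right).
\end{equation}
Applying \eqref{speed} to $e^{-\ii t|s|}\zeta(s)$, we find
\begin{equation}\label{short}
\|Z_a^D(t)-Z_a(t)\|=O(r^{-\infty})\quad\text{for }|t|\leq t_0:=\mu^{1/2}r/2.
\end{equation}

For $a\geq1$, choose $\vartheta_a\in C_0^\infty(\cU_a)$ with $0\leq\vartheta_a\leq1$ and $|\nabla^N\vartheta_a|\leq C_N\sigma^{-N}$, equal to one within distance $2\sigma$ of $\xi_a$. Then
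\begin{equation}\label{momentum}
\|(1-\vartheta_a)X_a\|\leq\int_{|\xi|\geq\sigma}|\widehat\eta(\xi)|\ud\xi=O(r^{-\infty}).
\end{equation}
In the same way $\|Z_0(0)\|=O(r^{-\infty})$, because $\zeta(B)=\zeta(B)\one_{\{b_1\leq2\}}$. By \eqref{short} and \eqref{traceclass}, the term $a=0$ in \eqref{goal} is $O(r^{-\infty})$.

For $a\geq1$, let $I_a=\{j:|b_j(\xi_a)-1|\leq4w\}$. The $b_j$ are uniformly Lipschitz, so $\zeta(b_j)=0$ on $\cU_a$ if $j\notin I_a$. We call $a$ \emph{regular} if all the functions $b_j$ with $j\in I_a$ coincide on $\cU_a$, and \emph{singular} otherwise.

\emph{Step 2: motion of regular packets.} Let $a$ be regular. We claim that for some $v\in\R^n$ with $|v|\leq C$,
\begin{equation}\label{packet}
\|\one_{\R^n\setminus(3Q+tv)}Z_a(t)\|=O(r^{-\infty})\quad\text{for }|t|\leq r^{9/8}.
\end{equation}
If no $j$ satisfies $|b_j(\xi_a)-1|\leq2w$, then $\zeta(B)\vartheta_a=0$, and \eqref{momentum} gives the claim with $v=0$. Otherwise, let $b$ be the common value of the $b_j$, $j\in I_a$, on $\cU_a$. The eigenvalue $b(\xi_a)^2$ is at distance at least $2w$ from the rest of the spectrum of $L(\xi_a)$.

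For complex $\xi$ with $|\xi-\xi_a|\leq1$, the form of $L(\xi)-L(\xi_a)$ is bounded by $C|\xi-\xi_a|$ times the form of $L(\xi_a)+1$. Hence, if $|\xi-\xi_a|<cw$, the resolvent of $L(\xi)$ has norm $O(w^{-1})$ on the circle of radius $w$ around $b(\xi_a)^2$; see \cite[Chapter VII]{Kat95}. The Riesz projection $\Pi(\xi)$ of this circle is therefore holomorphic and bounded. The mean of the enclosed eigenvalues is holomorphic, equals $1+O(w)$, and coincides with $b^2$ on $\cU_a$. Cauchy's estimates give
\[
\|\nabla^N\Pi\|\leq C_Nw^{-N},\quad|\nabla^Nb|\leq C_Nw^{1-N}\quad\text{on }\cU_a,\quad N\geq1.
\]

Let $v=\nabla b(\xi_a)$ and $M=e^{-\ii tB}\zeta(B)\vartheta_a$. Then
\[
e^{\ii tv\cdot\xi}M(\xi)=e^{-\ii t(b(\xi)-v\cdot\xi)}\,\zeta(b(\xi))\,\vartheta_a(\xi)\,\Pi(\xi).
\]
For $|t|\leq r^{9/8}$, the gradient of the phase is $O(|t|\sigma/w)=O(r^{7/8})$. Its derivatives of order $N\geq2$ are $O(|t|w^{1-N})=O(r^{7N/8})$. The derivatives of order $N$ of the other factors are $O(r^{N/2})$. So the derivatives of order $N$ of the product are $O(r^{7N/8})$. Now \eqref{packet} follows from Lemma \ref{lem-move} and \eqref{momentum}.

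\emph{Step 3: the regular terms.} Let $T=c\min\{r^{9/8},(rR)^{1/2}\}$ with $c$ small. By Lemma \ref{lem-geometry}, for each regular $a$ there is a sign such that $d\geq r$ on $3Q+tv$ for $0\leq\pm t\leq T$.

Let $\zeta_1$ be a fixed even cutoff with values in $[0,1]$, equal to one near $\pm1$ and to zero near $0$. Put $F(s)=e^{-\ii t'|s|}\zeta_1(s)$, where $|t'|\leq t_0$. Then
\[
Z_a^D(t+t')-Z_a(t+t')=F(B_D)\left(Z_a^D(t)-Z_a(t)\right)+\left(F(B_D)-F(B)\right)Z_a(t).
\]
The operator $F(B_D)$ is a contraction. If $0\leq\pm t\leq T$, the last term is $O(r^{-\infty})$ by \eqref{packet} and \eqref{speed}. After $O(r^{1/8})$ steps, \eqref{short} extends to $0\leq\pm t\leq T$.

By \eqref{fourier}, Lemma \ref{lem-tauber} now applies with this $T$. Write $K_T(s)=\zeta(s)^2(1+T|s-1|)^{-2}$ for $s\geq0$. Up to $O(r^{-\infty})$, the regular terms of \eqref{goal} add up to at most
\begin{equation}\label{regular}
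C\tr(\eta K_T(B)\eta)\leq Cr^n\sum_j\int_{\T_h^*}K_T(b_j(\xi))\ud\xi\leq\frac{Cr^n}{T}.
\end{equation}
Here we used \eqref{trace}, and then Lemma \ref{lem-bands} without the condition on $\delta_j$, on dyadic ranges of $|b_j-1|$.

\emph{Step 4: the singular terms.} Let $a$ be singular. At some point of $\cU_a$, the $b_j$ with $j\in I_a$ take at least two values, and these values differ by at most $9w$. Hence $\delta_j(h\xi)\leq10wh$ for all $j\in I_a$ and all $\xi\in\cU_a$.

By \eqref{short}, Lemma \ref{lem-tauber} applies with $t_0$ in place of $T$. The term of \eqref{goal} with index $a$ is therefore at most
\[
C\|K_{t_0}(B)^{1/2}X_a\|_2^2+O(r^{-\infty})\leq C\|K_{t_0}(B)^{1/2}\vartheta_a\eta\|_2^2+O(r^{-\infty}).
\]
This inequality uses \eqref{momentum}, \eqref{traceclass} and $\|Y\|_2^2\leq\|Y\|\|Y\|_1$. We sum over the singular $a$, using \eqref{trace}, the bounded overlap of the $\cU_a$ and Lemma \ref{lem-bands}. Up to $O(r^{-\infty})$, the sum is at most
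\[
Cr^n\sum_j\int_{\{\delta_j(h\xi)\leq10wh\}}K_{t_0}(b_j(\xi))\ud\xi\leq Cr^{n-1}w^\alpha.
\]
Together with \eqref{regular}, this proves the proposition with $\gamma=\min\{1/8,\alpha/4\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-weyl}}

Let $\varrho\geq0$ be a radial mollifier supported in the unit ball, and let $\varrho_r=r^{-n}\varrho(\cdot/r)$. Set $\psi_r=\varrho_r*\one_{\{d>2r\}}$. Then $\psi_r=0$ where $d\leq r$, and $\psi_r=1$ where $d\geq3r$. In particular $\psi_r\equiv0$ if $r\geq CR$.

The function $\psi_r-\psi_{2r}$ is supported in $\{r\leq d\leq6r\}$. A partition of unity splits it into $O((R/r)^{n-1})$ pieces $\psi$. Each piece is smooth at scale $r$ and supported in the middle half of a cube of side $r/(20\sqrt n)$, whose centre satisfies $d\geq r/2$. We may write $4\psi=(\eta+\psi)^2-(\eta-\psi)^2$, where $\eta$ is a cutoff in that cube equal to one on the support of $\psi$. So Proposition \ref{prop-local} gives, for $r\geq r_1:=20\sqrt n\,r_0$,
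\begin{equation}\label{layer}
\left|\int(\psi_r-\psi_{2r})\left(e_D(1;y)-e(1;y)\right)\ud y\right|\leq CR^{n-1}\left(r^{-\gamma}+(r/R)^{1/2}\right).
\end{equation}
We sum this over $r=2^lr_1\leq CR$. The part of $D$ where $\psi_{r_1}\neq1$ has volume $O(R^{n-1})$, and both spectral functions are bounded. Therefore
\[
\int_De_D(1;y)\ud y=\int_De(1;y)\ud y+O(R^{n-1})=|D|h^{-n}\cN(h^2)+O(R^{n-1}).
\]
The second equality follows from \eqref{trace}, since the period cells that meet $\pa D$ have total volume $O(R^{n-1})$. With $R=\lda^{1/2}$ and $h=\va\lda^{1/2}$, the left side is $N_\va(\lda)$ and $|D|h^{-n}=\va^{-n}|\om|$. \qed

\subsection{Proof of Theorem \ref{thm-surface}}

We now take period $h=1$, $R=\va^{-1}$ and $D=R\om$. Fix $E\in(0,\infty)\setminus\cT$. After a dilation by $\sqrt{E'}$, we see that \eqref{layer} holds with $E'$ in place of the energy $1$, uniformly for $E'$ near $E$ and $r$ large.

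\emph{Step 1: equidistribution.} Let $m\in\Z^n\setminus\{0\}$. By hypothesis, the tangential gradient of $m\cdot x$ is nonzero almost everywhere on $\pa\om$. The image of surface measure under $x\mapsto m\cdot x$ is thus absolutely continuous. The Riemann--Lebesgue lemma and trigonometric approximation give
\begin{equation}\label{equi}
\int_{\pa\om}\Phi(x/\va,x)\ud S\to\int_{\pa\om}\int_{\T^n}\Phi(y,x)\ud y\ud S\quad\text{for }\Phi\in C(\T^n\times\pa\om).
\end{equation}
Solve $\Delta\Psi=e(E';\cdot)-\cN(E')$ on $\T^n$. For bounded $E'$, the fields $\nabla\Psi$ have mean zero and form a precompact subset of $C(\T^n)$. The divergence theorem and \eqref{equi} show that, uniformly in $E'$,
\begin{equation}\label{remainder}
N_\va(\va^{-2}E')-\va^{-n}|\om|\cN(E')=\int_D\left(e_D(E';y)-e(E';y)\right)\ud y+o(R^{n-1}).
\end{equation}
Fix a large dyadic number $K$ and a small $\delta>0$, and let $r$ be the dyadic number in $[\delta R,2\delta R)$. We split the integral with the weights $1-\psi_K$, $\psi_K-\psi_r$ and $\psi_r$. By \eqref{layer}, the second part is at most $CR^{n-1}(K^{-\gamma}+\delta^{1/2})$ in absolute value.

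\emph{Step 2: the boundary layer.} Let $p(t)=1-(\varrho*\one_{\{x_n>2\}})(te_n)$. Then $1-\psi_K-p(d/K)\to0$ uniformly on $D$ as $\va\to0$. For a unit vector $\nu$, put $\HH(y,\nu,t)=\{z:(z-y)\cdot\nu<t\}$. We define
\begin{equation}\label{surface}
\begin{aligned}
\cS_K(E)&=\int_{\pa\om}\int_{\T^n}\int_0^\infty p(t/K)\left(e_{\HH(y,\nu(x),t)}(E;y)-e(E;y)\right)\ud t\ud y\ud S(x),\\
\cS(E)&=\lim_{l\to\infty}\cS_{2^l}(E).
\end{aligned}
\end{equation}
The existence of the limit is shown below.

Fix $t,\tau>0$, and let $y=x/\va-t\nu(x)$ with $x\in\pa\om$. In any ball of fixed radius around $y$, the boundaries of $D$ and $\HH(y,\nu(x),t)$ are $O(\va)$ apart. The maximum principle, \eqref{aronson} and the boundary H\"older estimate of De Giorgi--Nash then give
\[
G_D(\tau;y,y)-G_{\HH(y,\nu(x),t)}(\tau;y,y)\to0
\]
uniformly in $x$. For the same reasons, $G_{\HH(y,\nu,t)}(\tau;y,y)$ is continuous in $(y,\nu)$; it is also periodic in $y$. The coordinates $(x,t)\mapsto y$ have Jacobian $\va^{1-n}(1+O(\va t))$. By \eqref{equi} and dominated convergence,
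\[
\va^{n-1}\int_D(1-\psi_K)G_D(\tau;y,y)\ud y\to\int_{\pa\om}\int_{\T^n}\int_0^\infty p(t/K)G_{\HH(y,\nu(x),t)}(\tau;y,y)\ud t\ud y\ud S.
\]
The same holds with the whole-space kernel on both sides.These integrals are Laplace--Stieltjes transforms of nondecreasing functions of the energy. By the continuity theorem, those functions converge at the continuity points of their limits. By monotonicity, the convergence persists if the energy tends to such a point as $\va\to0$. Hence, for $E$ outside a countable set and all dyadic $K$,
\[
\va^{n-1}\int_D(1-\psi_K)\left(e_D(E';y)-e(E';y)\right)\ud y\to\cS_K(E)\quad\text{as }\va\to0,\ E'\to E.
\]
By \eqref{layer}, $|\cS_K(E)-\cS_{2K}(E)|\leq CK^{-\gamma}$ for large $K$. Thus $\cS(E)$ exists.

\emph{Step 3: the interior.} Let $V(s)=\int\psi_r(e_D(s^2;y)-e(s^2;y))\ud y$. By \eqref{layer}, $|V|\leq CR^{n-1}$ in a neighbourhood of $\sqrt E$. Let $\zeta_0\in C_0^\infty(0,\infty)$ be supported in this neighbourhood and equal to one near $\sqrt E$. We have to estimate $\int fV$, where $f(s)=2s/\rho$ for $\sqrt E\leq s\leq\sqrt{E+\rho}$ and $f=0$ elsewhere.

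Let $f_1$ be the mollification of $f$ at scale $1/r$ by a Schwartz kernel whose Fourier transform is supported in $\{|t|\leq\mu^{1/2}r/2\}$. The total variation of $f$ is $O(1/\rho)$, so
\[
\|f-\zeta_0f_1\|_{L^1}\leq\frac{C}{r\rho}\leq\frac{C\va}{\delta\rho}.
\]
Next, put $F(s)=\int_{|s|}^\infty\zeta_0f_1$. Then $\int\zeta_0f_1V=\tr(\psi_r(F(B_D)-F(B)))$. The function $F$ is bounded, and $\int_{|t|\geq\mu^{1/2}r}|\widehat F|=O(r^{-\infty})$. By \eqref{speedtrace}, the trace tends to zero as $\va\to0$. Hence $\int fV=o(R^{n-1})$ for fixed $\delta$.

To conclude, average \eqref{remainder} over $E'\in[E,E+\rho]$ and multiply by $\va^{n-1}$. Then let $\va\to0$, followed by $K\to\infty$ and $\delta\to0$. \qed

\section{Convergence of Eigenvalues}\label{sec-rate}

In this section $\om$ is $C^{1,1}$ or convex, so that the domain of $\cL_0$ is $H^2(\om)\cap H_0^1(\om)$. Functions on $\om$ are real and are extended by zero. For $\va\in[0,1]$ we set $T_\va=\cL_\va^{-1}$, and we denote the bilinear form of $\cL_\va$ on $\R^n$ by $a_\va$, with $a_\va(u)=a_\va(u,u)$. Let $P$ be the Fourier projection onto $\{|\xi|\leq1/\va\}$.

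\subsection{The quadratic form of the resolvent}

Let $g,g_1,g_2\in PL^2(\R^n)$, and let $F$ be periodic. We use two elementary facts:
\begin{gather}
\int F^\va g_1g_2=\left(\int_{\T^n}F\right)\int g_1g_2\quad\text{for }F\in L^1(\T^n),\label{exact}\\
\|F^\va g\|_{L^2(O)}\leq C\|F\|_{L^2(\T^n)}\left(\|g\|_{L^2(O')}+\va\|\nabla g\|\right).\label{localband}
\end{gather}
Here $O$ is any measurable set and $O'$ is its $\sqrt n\,\va$-neighbourhood. Both rest on the Plancherel--P\'olya inequality $\sum_Y|Y|\sup_Y|g|^2\leq C\|g\|^2$, where $Y$ runs over the cells of $\va\Z^n$. Indeed, \eqref{exact} holds for trigonometric polynomials because $g_1g_2$ has frequencies at most $2/\va$, and it extends by density. For \eqref{localband}, use $\sup_Y|g|\leq\inf_Y|g|+C\va\sup_Y|\nabla g|$.

\begin{lem}\label{lem-form}
Let $f\in L^2(\om)$ and $u=T_0f$. Then
\[
|\langle(T_\va-T_0)f,f\rangle|\leq C\va\left(\int_{\pa\om}|\nabla u|^2\ud S+\|f-Pf\|\,\|\nabla u\|\right)+C\va^2\|f\|^2.
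\]
\end{lem}

\begin{proof}
Put $\cE^2=\va\int_{\pa\om}|\nabla u|^2\ud S+\va^2\|f\|^2$. We integrate along segments transversal to $\pa\om$ and use $\|u\|_{H^2(\om)}\leq C\|f\|$. This shows that $\nabla u$ and $u/\va$ have $L^2$ norm $O(\cE)$ in any layer of width $O(\va)$ along $\pa\om$. Consequently $\|\nabla u(\cdot+y)-\nabla u\|\leq C\cE$ on $\R^n$ for $|y|\leq\va$. Averaging the square in $y$ and applying Plancherel's theorem, we find that $U=Pu$ satisfies
\begin{equation}\label{U}
\va^{-1}\|u-U\|+\|\nabla(u-U)\|+\va\|\nabla^2U\|\leq C\cE.
\end{equation}

Let $V=U+\va\chi_j^\va\pa_jU$, so that
\[
\nabla V=(e_j+\nabla\chi_j)^\va\pa_jU+\va\chi_j^\va\nabla\pa_jU.
\]
Let $\phi=\min\{1,\va^{-1}\dist(\cdot,\R^n\setminus\om)\}$, $O=\{\phi<1\}$ and $v=\phi V\in H_0^1(\om)$. Then $v=V$ outside $O$. By \eqref{localband}, \eqref{U} and the layer estimate,
\begin{equation}\label{V}
\|\nabla V\|_{L^2(O)}+\|\nabla v\|_{L^2(O)}+\va^{-1}\|V\|_{L^2(O)}\leq C\cE.
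\end{equation}
We estimate the three terms on the right of the identity
\[
\langle T_\va f,f\rangle=2\langle f,v\rangle-a_\va(v)+a_\va(T_\va f-v).
\]

By \eqref{U} and \eqref{V}, $\langle f,v\rangle=\langle f,u\rangle+\va\langle f,\chi_j^\va\pa_jU\rangle+O(\cE^2)$. By \eqref{exact}, $\langle Pf,\chi_j^\va\pa_jU\rangle=0$ and $\|\chi_j^\va\pa_jU\|\leq C\|\nabla u\|$. Hence
\[
|\langle f,v\rangle-\langle f,u\rangle|\leq C\va\|f-Pf\|\,\|\nabla u\|+C\cE^2.
\]

Next, $a_\va(v)=a_\va(V)+O(\cE^2)$ by \eqref{V}. The mean of $A(e_j+\nabla\chi_j)\cdot(e_i+\nabla\chi_i)$ is $\widehat A_{ij}$. So \eqref{exact} gives constants $c_{ijl}$ with
\[
a_\va(V)=a_0(U)+\va c_{ijl}\int_{\R^n}\pa_iU\,\pa_j\pa_lU+O(\va^2\|\nabla^2U\|^2).
\]
The middle integral vanishes, because $|\widehat U|$ is even. Moreover $a_0(u)-a_0(U)=a_0(u-U)$. Thus $a_\va(v)=\langle f,u\rangle+O(\cE^2)$.

Finally, there are flux correctors $\sigma_{lij}=-\sigma_{ilj}\in H^1(\T^n)$ with $\pa_l\sigma_{lij}=e_i\cdot A(e_j+\nabla\chi_j)-\widehat A_{ij}$; see \cite{She18}. For $\varphi\in C_0^\infty(\om)$ they give
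\[
a_\va(V,\varphi)-a_0(U,\varphi)=\va\int(A_{il}\chi_j-\sigma_{lij})^\va\,\pa_l\pa_jU\,\pa_i\varphi=O(\cE\|\nabla\varphi\|).
\]
Since $a_\va(T_\va f,\varphi)=a_0(u,\varphi)$, we conclude from \eqref{U} and \eqref{V} that $a_\va(T_\va f-v)\leq C\cE^2$.
\end{proof}

\begin{lem}\label{lem-rellich}
Let $f$ and $u$ be as above, let $\lda>0$, and put $X=\langle|T_0-\lda^{-1}|f,f\rangle$. Then
\[
\int_{\pa\om}|\nabla u|^2\ud S+\|f-Pf\|\,\|\nabla u\|\leq CX^{1/2}\|f\|+C(\lda^{-1}+\va)\|f\|^2.
\]
\end{lem}

\begin{proof}
Choose a smooth vector field $W$ with $W\cdot\nu\geq c$ on $\pa\om$. Rellich's identity reads
\[
\int_{\pa\om}(W\cdot\nu)\widehat A\nabla u\cdot\nabla u\ud S=-2\int_\om f\,W\cdot\nabla u+O(\|\nabla u\|^2).
\]
Since $2\int u\,W\cdot\nabla u=-\int u^2\dv W$, it follows that for every $z\geq0$,
\begin{equation}\label{rellich}
\int_{\pa\om}|\nabla u|^2\ud S\leq C\left(\|\nabla u\|^2+z\|u\|^2+\|f-zu\|\,\|\nabla u\|\right).
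\end{equation}
Split $f=f'+f''$, where $f'$ is the component on the eigenvalues of $\cL_0$ below $\lda/2$. Let $u'=T_0f'$ and $u''=T_0f''$. We have $\|\nabla u'\|\leq C\min\{X^{1/2},\|f\|\}$, while
\[
\|\nabla u''\|^2+\lda\|u''\|^2\leq C\lda^{-1}\|f\|^2,\quad\|f''-\lda u''\|^2\leq\lda X.
\]
The bound for the boundary integral follows from \eqref{rellich}, used with $z=0$ for $u'$ and with $z=\lda$ for $u''$.

Now split $f$ at the eigenvalue $2\lda$ instead. The upper part has norm at most $(2\lda X)^{1/2}$. The lower part belongs to $H_0^1(\om)$, and its gradient has norm at most $C\lda^{1/2}\|f\|$. Hence
\[
\|f-Pf\|\leq\min\left\{\|f\|,\ C\lda^{1/2}\left(\va\|f\|+X^{1/2}\right)\right\}.
\]
Multiplying by $\|\nabla u\|\leq C(X^{1/2}+\lda^{-1/2}\|f\|)$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-rate}}

Let $\lda=\lda_{0,k}$. Lemmas \ref{lem-form} and \ref{lem-rellich} and Young's inequality give
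\[
|\langle(T_\va-T_0)f,f\rangle|\leq X+C(\va\lda^{-1}+\va^2)\|f\|^2.
\]
On the span of the first $k$ eigenfunctions of $\cL_0$, we have $\langle T_0f,f\rangle-X=\lda^{-1}\|f\|^2$. On the orthogonal complement of the first $k-1$, we have $\langle T_0f,f\rangle+X=\lda^{-1}\|f\|^2$. By the min--max principle,
\[
|\lda_{\va,k}^{-1}-\lda^{-1}|\leq C(\va\lda^{-1}+\va^2).
\]
Since $\mu^2\lda\leq\lda_{\va,k}\leq\mu^{-2}\lda$, this proves \eqref{rate}.

The lower bound comes from a one-dimensional computation of the kind made in \cite{SV93,CZ00a}. Let $a>0$ be a smooth nonconstant function on $\T^1$, and let $A=\operatorname{diag}(a(y_1),\dots,a(y_n))$. In one dimension, $\widehat a$ is the harmonic mean of $a$ and $\chi'=\widehat a/a-1$. The lowest Bloch wave and its energy are
\[
\varphi(y,\theta)=e^{\ii\theta y}\left(1+\ii\theta\chi(y)+O(\theta^2)\right),\quad\omega_1(\theta)^2=\widehat a\,\theta^2\left(1-\theta^2\int_0^1\chi^2+O(\theta^4)\right).
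\]
The second formula is second-order perturbation theory for the equation $-g''=\omega_1^2a^{-1}g$, which the flux $g=a\varphi'$ satisfies.

The argument of $\varphi$ is odd in $\theta$, so it equals $\theta(y+\chi(y))+O(\theta^3)$ uniformly in $y$. For small $\theta>0$ it increases with $y$. By Sturm's oscillation theorem, if $\va j$ is small, then the $j$-th Dirichlet eigenvalue on $(0,1)$ is $\ell_{\va,j}=\va^{-2}\omega_1(\theta)^2$, where
\[
\theta\left(\va^{-1}+\chi(\va^{-1})-\chi(0)+O(\theta^2)\right)=\pi j.
\]
Translate $a$ so that $\chi$ is minimal at $0$, and let $\va^{-1}$ run through maximum points of $\chi$. With $\ell_{0,j}=\widehat a\pi^2j^2$, we obtain
\[
\ell_{\va,j}\leq\ell_{0,j}-c\left(\va\ell_{0,j}+\va^2\ell_{0,j}^2\right)\quad\text{for }\va j\leq c.
\]
The eigenvalues on $(0,1)^n$ are sums of $n$ such numbers, and the sums satisfy the same inequality with $c/n$ in place of $c$. Its right side increases with the homogenized eigenvalue in this range. Hence the inequality survives the ordering of the eigenvalues. \qed

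In this example $q(\theta)=\widehat a\,(\int_0^1\chi^2)\sum_i\theta_i^4$, so $\beta>0$.

\subsection{Proof of Corollary \ref{cor}}

Write $\lda=\lda_{0,k}$, and recall that $\lda_{\va,k}$ is comparable to $\lda$. The formula \eqref{cor1} is trivial unless $\lda$ is large and $\va^2\lda$ is small. By \eqref{lower} and \eqref{burnett}, there is $c_0=c_0(\widehat A)>0$ with
\[
\left(|\om|\cN(E)\right)^{2/n}=c_0\left(E+\beta E^2+O(E^3)\right)\quad\text{as }E\to0.
\]
We apply Theorem \ref{thm-weyl} at $\lda_{\va,k}$ and just below it, and we do the same for the constant matrix $\widehat A$. This gives
\[
\lda_{\va,k}+\beta\va^2\lda_{\va,k}^2+O(\va^4\lda^3)=c_0^{-1}k^{2/n}+O(\lda^{1/2})=\lda+O(\lda^{1/2}),
\]
and \eqref{cor1} follows. By \eqref{rate}, the left side of \eqref{cor2} is at most $C\sum_kt(\va\lda_{0,k}+\va^2\lda_{0,k}^2)e^{-ct\lda_{0,k}}$. Since $\lda_{0,k}$ is comparable to $k^{2/n}$, this proves \eqref{cor2}. \qed

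\appendix

\section{Proof of Lemma \ref{lem-bands}}\label{app}

\subsection{Small energies}

Take $\tau_0\leq1/2$, and let $h\leq h_0$ with $h_0=h_0(A)$ small. By \eqref{lower}, only $j=1$ and $|\theta|\leq Ch$ contribute. There the radial derivative of $\omega_1$ is bounded below, by \eqref{burnett} and analyticity. So the measure is at most $Ch^n\tau$. Moreover $\omega_2-\omega_1\geq c$ near the origin, and hence $\delta_1\geq c>h_0$ there. The set is thus empty if $w\leq1$. This proves the estimate for $h\leq h_0$.

\subsection{The remaining energies}

We use the basic properties of subanalytic sets, together with two results from \cite{BM88}.
\begin{enumerate}
\item[(U)] A compact subanalytic set of dimension $n$ is the image of a compact real analytic $n$-manifold under an analytic map \cite[Theorem 0.1]{BM88}.
\item[(R)] Let $g$ be an analytic function on a real analytic manifold, not identically zero on any component. Then there is a proper surjective analytic map from a manifold of the same dimension, such that the pullback of $g$ is locally a monomial times a nonvanishing function \cite[Corollary 4.9]{BM88}.
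\end{enumerate}

Fix $j$. Locally in $\theta$, the eigenvalues below a level outside the spectrum are the roots of a monic polynomial with analytic coefficients \cite[Chapter VII]{Kat95}. Hence each $\omega_i$ is subanalytic. Only finitely many $i$ and a bounded set of $\theta'$ matter in the definition of $\delta_j$ on $Y^*$. So $\delta_j$ is subanalytic, and it is clearly Lipschitz. The set $\{i:\omega_i(\theta)=\omega_j(\theta)\}$ is locally constant on an open dense set of $\theta$, where $\delta_j>0$. Thus $\{\delta_j=0\}$ is a subanalytic set with empty interior, and it has measure zero.

Apply (U) to the graph of $(\omega_j,\delta_j)$ over $Y^*$. We obtain a compact $n$-manifold $M$ and an analytic map $p:M\to\R^n$ with image $Y^*$, such that $f=\omega_j\circ p$ and $g=\delta_j\circ p$ are analytic. We discard the components of $M$ on which $g\equiv0$, since their images are null sets. By (R), we may assume that $M$ is covered by the interiors of finitely many compact coordinate cubes, in each of which $g$ is $u_1^{k_1}\cdots u_n^{k_n}$ times a nonvanishing function.

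Restrict $f$ to the coordinate subspaces $\{u_i=0\text{ for }i\in S\}$ of these cubes, for all $S\subset\{1,\dots,n\}$. Let $\mathcal C_j$ be the set of all critical values of these restrictions, where the origin counts as a critical point if $S=\{1,\dots,n\}$. An analytic function has finitely many critical values on a compact set, so $\mathcal C_j$ is finite. We define
\[
\cT=\left\{h^2:\ h\geq h_0,\ h\in\textstyle\bigcup_j\mathcal C_j\right\}.
\]
Since $\mathcal C_j$ lies in the range of $\omega_j$, the set $\cT$ has finitely many points in each bounded interval.

Let $x\in M$ with $f(x)\notin\mathcal C_j$. In a coordinate cube around $x$, put $S=\{i:u_i(x)=0\}$. Then $\pa_{u_l}f(x)\neq0$ for some $l\notin S$. In a small box around $x$, the condition $|f-h|\leq\tau$ confines $u_l$ to an interval of length $C\tau$ once the other coordinates are fixed. For small $w$, the condition $g\leq w$ forces $|u_i|\leq Cw^\alpha$ for some $i\in S$, with $\alpha>0$ fixed. By Fubini's theorem, the two conditions define a subset of the box of measure at most $C\tau\min(w,1)^\alpha$.

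Now let $J$ be compact and disjoint from $\cT$, and put $J'=\{h\geq h_0:h^2\in J\}$. Finitely many such boxes cover the preimage under $f$ of a neighbourhood of $J'$. The map $p$ is Lipschitz, the elements of $J'$ are bounded above and below, and only finitely many $j$ contribute. This proves the estimate for $h\in J'$, provided $\tau_0$ is small. \qed

\end{document}
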